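\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amssymb,enumerate}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\dC}{\mathbb{C}}
\newcommand{\dE}{\mathbb{E}}
\newcommand{\dN}{\mathbb{N}}
\newcommand{\dP}{\mathbb{P}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\veps}{\varepsilon}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\weak}{\rightsquigarrow}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\numberwithin{equation}{section}

\title[Bulk, edge and outliers of heavy-tailed Markov matrices]
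{Heavy-tailed random Markov chains on the oriented complete graph: bulk, edge and outliers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Markov matrix whose rows are normalized i.i.d.\ non-negative weights with a regularly varying tail of index $\al$. For $\al\in(0,1)$, we show that the empirical measure of the eigenvalues converges almost surely, with no smoothness assumption on the weights. The limit is equivalent to the Lebesgue measure on a disc of explicit radius $r_\al<1$. The eigenvalues outside this disc converge to a point process generated by short cycles, and the spectral gap has a non-degenerate limit law. This proves the conjecture of Bordenave, Caputo, Chafa\"\i\ and Piras on the support, and disproves their conjecture on the spectral gap. For $\al\in[1,2)$, we establish in probability the convergence that they predicted.
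\end{abstract}

\maketitle
{\footnotesize\tableofcontents}

\section{Introduction}

Let $X_{i,j}$, $i,j\geq1$, be i.i.d.\ copies of a non-negative random variable $\bx$, and let $X=(X_{i,j})_{i,j\leq n}$. The random walk on the oriented complete graph with these weights has transition matrix
\[
M_{i,j}:=\frac{X_{i,j}}{\rho_i},\qquad \rho_i:=\sum_{j=1}^nX_{i,j}.
\]
If $\rho_i=0$ we set $M_{i,j}=1/n$. Almost surely this occurs for finitely many $n$ only, so the convention does not affect the results. We label the eigenvalues of $M$ so that $1=\la_1\geq|\la_2|\geq\cdots\geq|\la_n|$. For a square matrix $N$, we write $\mu_N$ and $\nu_N$ for the empirical measures of its eigenvalues and of its singular values. The symbol $\weak$ stands for weak convergence.

When $\bx$ has finite variance and a bounded density, the rescaled spectrum obeys the circular law \cite{BCCm}. Bordenave, Caputo, Chafa\"\i\ and Piras \cite{BCCP} considered weights with a bounded density such that $t^\al\dP(\bx\geq t)$ has a positive limit, for some $\al\in(0,1)$. They proved that almost surely $\mu_M\weak\mu_\al$, where $\mu_\al$ is an isotropic law on the unit disc which is concentrated neither at the origin nor on the unit circle. They also made three predictions:
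\begin{enumerate}[(a)]
\item $\mu_\al$ is supported on a disc of radius $r_\al<1$, with $r_\al\to1$ as $\al\to0$ and $r_\al\to0$ as $\al\to1$; heuristics suggested $r_\al\sim\sqrt{1-\al}$;
\item with high probability, $|\la_2|\leq r_\al$ for some constant $r_\al<1$;
\item for $\al\in(1,2)$, and with a logarithmic correction for $\al=1$, the rescaled spectrum has the same limit $\mu'_\al$ as that of an i.i.d.\ heavy-tailed matrix \cite[Th.~1.2]{BCCnh}.
\end{enumerate}

In this paper we settle these three questions. Our only assumption is:
\begin{enumerate}
\item[(H)] $t\mapsto\dP(\bx>t)$ is regularly varying at infinity with index $-\al$, where $\al\in(0,2)$.
\end{enumerate}
In particular, $\bx$ may be discrete. Set $a_n:=\inf\{a\geq1:n\dP(\bx>a)\leq1\}$ and
\[
\kappa_n:=1\quad\text{if }\al<1,\qquad \kappa_n:=n\,\dE[\bx\wedge a_n]/a_n\quad\text{if }\al\geq1.
\]
For Pareto weights, that is $\dP(\bx>t)=t^{-\al}$ for $t\geq1$, one has $\kappa_n\sim\log n$ if $\al=1$ and $\kappa_n\sim n^{1-1/\al}\,\dE\bx$ if $\al>1$. The law $\mu_\al'$ is the limit of $\mu_{X/a_n}$ for these weights.

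\begin{theorem}[Eigenvalues]\label{th:bulk}
Assume (H). If $\al\in(0,1)$, then $\mu_M\weak\mu_\al$ almost surely. If $\al\in[1,2)$, then $\mu_{\kappa_nM}\weak\mu'_\al$ in probability.
\end{theorem}

The proof uses Hermitization, as in \cite{BCCP}. The density is replaced by a small ball estimate which holds at the scale of the stable law. We combine it with the distance method of Rudelson and Vershynin \cite{RV} and the negative second moment identity of Tao and Vu \cite{TV}. The exceptional probability is $n^{-1/\al+o(1)}$. It is summable only for $\al<1$, and we do not obtain almost sure convergence for $\al\geq1$.

Next, let $\al\in(0,1)$, and define a measure on $(0,1)$ and its moments by
\[
\Lambda(\dd w):=\frac{\sin\pi\al}{\pi}\,w^{-\al-1}(1-w)^{\al-1}\dd w,\qquad
\phi(s):=\int w^s\Lambda(\dd w)=\frac{\Gamma(s-\al)}{\Gamma(s)\Gamma(1-\al)}.
\]
This is the intensity of the Poisson--Dirichlet law PD($\al$) \cite{PY}. Set
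\begin{equation}\label{eq:ralpha}
r_\al:=\min_{1\leq s\leq2}\phi(s)^{1/s}\in(0,1).
\end{equation}

\begin{theorem}[Support and density]\label{th:disc}
For $\al\in(0,1)$, the support of $\mu_\al$ is the disc $\{|z|\leq r_\al\}$. Moreover $\mu_\al$ is absolutely continuous, and its density is bounded above and below by positive constants on each compact subset of $\{0<|z|<r_\al\}$.
\end{theorem}

The outer edge of sparse non-Hermitian models has recently been located through resolvent recursions on trees, by McKenzie \cite{McK} and by Coste and Zhu \cite{CZ}. The closest work is that of Heiny and Louvaris \cite{HL}, who study heavy-tailed rows normalized in $\ell^2$ and prove convergence of the eigenvalues under a bounded density assumption. They give a general criterion which expresses the outer radius through fractional moments of the weights in the recursion. For PD($\al$) weights their expression is \eqref{eq:ralpha}, so the form of that formula is not new; we derive it here by a direct argument.

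The new part of Theorem \ref{th:disc} concerns the interior of the disc. For the directed Erd\H{o}s--R\'enyi graph, the absence of annular gaps is left open in \cite{CZ}. For the present model, we read the recursion as that of the monomer-dimer model \cite{HeLi}. We then use a quantitative form of the concavity of the Bethe entropy, a property due to Vontobel \cite{V}; see also \cite{G}. We do not determine the behavior of the density at the origin or at the edge.

We now describe the eigenvalues outside the disc. Let $\Lambda_\ell$ be the image of $\Lambda^{\otimes\ell}$ under $(w_1,\dots,w_\ell)\mapsto w_1\cdots w_\ell$. Let $\Pi_\ell$, $\ell\geq1$, be independent Poisson processes with intensities $\Lambda_\ell/\ell$.

\begin{theorem}[Outliers and spectral gap]\label{th:out}
Assume (H) with $\al\in(0,1)$. As point processes on $\{|z|>r_\al\}$, in distribution for the vague topology,
\begin{equation}\label{eq:out}
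\sum_{k=1}^n\de_{\la_k}\longrightarrow\de_1+\sum_{\ell\geq1}\sum_{w\in\Pi_\ell}\sum_{z:\,z^\ell=w}\de_z.
\end{equation}
Moreover $|\la_2|$ converges in distribution to the law on $[r_\al,1]$ with distribution function
\[
F_\al(t)=\exp\Big(-\sum_{\ell\geq1}\frac1\ell\,\Lambda_\ell\big((t^\ell,1)\big)\Big),\qquad r_\al\leq t\leq1.
\]
One has $F_\al(r_\al)>0$, and $1-F_\al(1-\veps)\sim\frac{\sin\pi\al}{\pi\al}\,\veps^\al$ as $\veps\to0$.
\end{theorem}

Thus (b) is false for every constant smaller than $1$, although $(1-|\la_2|)^{-1}$ is tight. In contrast, for the walks on the directed configuration model studied in \cite{BZ}, with bounded degrees, $|\la_2|$ concentrates. The proof follows the characteristic polynomial method of \cite{BCGZ}, in the Poisson form found by Coste \cite{C}; see \cite{FHH} for symmetric weights normalized in $\ell^2$. The second moment bound used in that method only reaches the radius $\sqrt{1-\al}$. We go down to $r_\al$ by complex interpolation.

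\begin{remark}[Two regimes]\label{re:two}
The function $f=\log\phi$ is strictly convex, and $sf'(s)-f(s)$ increases from $f'(1)<0$ to $+\infty$ on $[1,\infty)$. Call $s_*$ its zero. The minimum in \eqref{eq:ralpha} is attained at $s_\al:=s_*\wedge2>1$.

With $\Psi=\Gamma'/\Gamma$, one has $s_*\geq2$ if and only if $g(\al):=2\Psi(2-\al)-2\Psi(2)-\log(1-\al)\leq0$. Here $g(0)=0$, $g(1^-)=\infty$, and $(1-\al)g'(\al)=1-2\sum_{k\geq1}(1-\al)(k+1-\al)^{-2}$ is increasing and negative at $0$. Hence $g$ has a single zero $\al_c$ in $(0,1)$, numerically close to $0.68$, and
\[
r_\al=\sqrt{1-\al}\ \text{ for }\al\leq\al_c,\qquad r_\al<\sqrt{1-\al}\ \text{ for }\al>\al_c.
\]
This is the freezing transition of directed polymers on trees \cite{DS}. As $\veps=1-\al\to0$, one has $\phi(1+t)=(1+O(\veps))\,\veps/(\veps+t)$ uniformly in $t\in[0,1]$. Optimizing in $t$ gives $r_\al\sim\e\,\veps\log(1/\veps)$.
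\end{remark}

Section \ref{se:sv} treats the singular values, and Section \ref{se:ev} proves Theorem \ref{th:bulk}. Section \ref{se:cp} proves \eqref{eq:out}. Section \ref{se:tree} proves Theorem \ref{th:disc} and completes the proof of Theorem \ref{th:out}. The letters $c,C$ denote positive constants which do not depend on $n$ and may change from line to line.

\section{Convergence of singular values}\label{se:sv}

\subsection{Rows of the Markov matrix}
We write $X_i$ and $M_i$ for the rows of $X$ and $M$. By (H) and Potter's bounds \cite[Th.~1.5.6]{BGT}, one has $a_n=n^{1/\al+o(1)}$, $n\dP(\bx>a_n)\to1$, and
\begin{equation}\label{eq:potter}
a_m\geq c\,(m/n)^{2/\al}a_n\quad(m\leq n),\qquad n\dP(\bx>ta_n)\leq Ct^{-\al/2}\quad(t\geq1).
\end{equation}
Let $\xi_1>\xi_2>\cdots$ be the Poisson process with intensity $\al t^{-\al-1}\dd t$ on $(0,\infty)$. For $\al<1$, the sum $S:=\sum_j\xi_j$ is a positive stable variable, so it has all negative moments. The sequence $\zeta_j:=\xi_j/S$ has law PD($\al$), and $\dE\sum_j\zeta_j^s=\phi(s)$. Under (H), the ranked row $M_1$ converges in distribution to $(\zeta_j)$, coordinate by coordinate \cite[Lem.~2.4]{BCCr}.

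\begin{lemma}[Rows]\label{le:rows}
Assume (H).
\begin{enumerate}[1.]
\item For $t\geq1$, $\dP(\rho_1>t\kappa_na_n)\leq Ct^{-\al/4}$.
\item If $\al<1$, then $n\dE M_{1,1}^s\to\phi(s)$ for $s\geq1$. For positive integers $k_1,\dots,k_d$, the sequence $n^d\,\dE[M_{1,1}^{k_1}\cdots M_{1,d}^{k_d}]$ has a finite limit which depends on the law of $\bx$ only through $\al$.
\item If $\al\geq1$, then $\kappa_n\to\infty$, $\rho_1/(\kappa_na_n)\to1$ in probability, $\|X_1\|/a_n$ is tight, and $\sup_n\dE\|\kappa_nM_1\|^{1/4}<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Karamata's theorem, $n\dE[\bx\wedge a_n]\leq C\kappa_na_n$ for all $\al$, and $\kappa_n\to\infty$ if $\al\geq1$. Truncating the weights at $\sqrt t\,a_n$ and using \eqref{eq:potter} and Markov's inequality gives part 1.

For $s>1$, the terms of rank larger than $k$ contribute at most $k^{1-s}$ to $\sum_jM_{1,j}^s$. Hence these power sums converge jointly in distribution to $\sum_j\zeta_j^s$. They are bounded by $1$, and equal to $1$ for $s=1$. The sum of $M_{1,j_1}^{k_1}\cdots M_{1,j_d}^{k_d}$ over distinct indices is a fixed polynomial in the power sums. Part 2 follows by exchangeability.

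Let $\al\geq1$. The sum $\sum_j(X_{1,j}/a_n)\wedge1$ has mean $\kappa_n$ and variance at most $\kappa_n$, and it differs from $\rho_1/a_n$ by a tight sequence. This gives the convergence of $\rho_1/(\kappa_na_n)$. Chernoff's bound also gives $\dP(\rho_1\leq\kappa_na_n/2)\leq\e^{-\kappa_n/8}$. Truncating at $ta_n$ and using Karamata's theorem,
\[
\dP(\|X_1\|>ta_n)\leq Cn\dP(\bx>ta_n)\leq Ct^{-1/2},\qquad t\geq1.
\]
Therefore $\dE\|\kappa_nM_1\|^{1/4}\leq\dE(2\|X_1\|/a_n)^{1/4}+\kappa_n^{1/4}\e^{-\kappa_n/8}\leq C$.
\end{proof}

\subsection{The limiting singular value laws}
We use the following results.

For $\al<1$ and Pareto weights, almost surely $\nu_{M-z}\weak\nu_{\al,z}$, where $\nu_{\al,z}$ depends only on $\al$ and $|z|$ and has all exponential moments \cite[Th.~1.1]{BCCP}. Moreover \cite[Sec.~4]{BCCP}, for almost all $z$,
\begin{equation}\label{eq:pot}
\int\log|z-\la|\,\mu_\al(\dd\la)=\int\log s\;\nu_{\al,z}(\dd s).
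\end{equation}
Under (H), almost surely $\nu_{X/a_n-z}\weak\nu'_{\al,z}$, a law which depends only on $\al$ and $z$; the pair $\mu'_\al,\nu'_{\al,z}$ also satisfies \eqref{eq:pot} \cite[Th.~1.1 and 1.2]{BCCnh}.

Changing one row of a matrix changes the number of its singular values in $[0,t]$ by at most one. Thus McDiarmid's inequality gives
\begin{equation}\label{eq:conc}
\dP\big(|\nu_{\kappa_nM-z}([0,t])-\dE\nu_{\kappa_nM-z}([0,t])|>\veps\big)\leq2\e^{-2n\veps^2}.
\end{equation}

\begin{lemma}[Singular values]\label{le:sv}
Assume (H) and fix $z\in\dC$. If $\al<1$, then $\nu_{M-z}\weak\nu_{\al,z}$ almost surely. If $\al\geq1$, then $\nu_{\kappa_nM-z}\weak\nu'_{\al,z}$ in probability.
\end{lemma}

\begin{proof}
Let $\al<1$. An even moment of $\dE\nu_{M-z}$ is a linear combination of terms $\frac1n\dE\,\tr\,W$, where $W$ is a word in $M$ and $M^\top$. Expand the trace and group the indices by their pattern of coincidences. Each pattern is a connected directed graph, with $v$ vertices and $e\geq v-1$ distinct edges. By Lemma \ref{le:rows} and the independence of the rows, it contributes $n^{v-1-e}$ times a sequence whose limit depends only on $\al$.

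So every even moment converges, and the limit is the same as for Pareto weights. For those weights it is the moment of $\nu_{\al,z}$, since the higher moments are bounded. The symmetrization of $\nu_{\al,z}$ is determined by its moments. Hence $\dE\nu_{M-z}\weak\nu_{\al,z}$, and \eqref{eq:conc} concludes.

Let $\al\geq1$. By Lemma \ref{le:rows}, the first row of $\kappa_nM-X/a_n$ tends to zero in probability. For each $\veps>0$, this matrix is therefore the sum of a matrix of rank $o(n)$, in probability, and of a matrix with Hilbert--Schmidt norm at most $\veps\sqrt n$. The claim follows from interlacing and the Hoffman--Wielandt inequality.
\end{proof}

\section{Convergence of eigenvalues}\label{se:ev}

The Hermitization lemma \cite[Lem.~4.3]{BC} states the following. Suppose that for almost all $z$, the measures $\nu_{N_n-z}$ converge to a deterministic law $\nu_z$ and integrate $\log$ uniformly, either almost surely or in probability. Then $\mu_{N_n}$ converges in the same sense to the law $\mu$ such that $\int\log|z-\la|\,\mu(\dd\la)=\int\log s\,\nu_z(\dd s)$ almost everywhere. We verify the uniform integrability with two estimates.

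\begin{proposition}[Smallest singular value]\label{pr:sn}
Assume (H). For all $R\geq1$ and $\veps>0$ there is $b>0$ such that, for large $n$ and all $w\in\dC$ with $|w|\leq R$ and $|1-w|\geq1/R$, the smallest singular value of $M-w$ satisfies
\[
\dP\big(s_n(M-w)\leq n^{-b}\big)\leq n^{-1/\al+\veps}.
\]
\end{proposition}

\begin{proposition}[Counting small singular values]\label{pr:weg}
Assume (H) and set $\gamma:=\al/(2\al+6)$. There is $C$ such that for all $n$, $z\in\dC$ and $t>0$,
\[
\dE\nu_{\kappa_nM-z}([0,t])\leq C(t^\gamma+n^{-1/4}).
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:bulk}]
Fix $z\neq1$ and write $\nu_n=\nu_{\kappa_nM-z}$. We may assume that $z$ is almost surely not an eigenvalue for any $n$, since this holds for almost all $z$.

If $\al<1$, then $\int s^2\dd\nu_n\leq2+2|z|^2$. If $\al\geq1$, use that the diagonal of $NN^*$ is majorized by its spectrum. Together with Lemma \ref{le:rows}, this gives $\dE\int s^{1/4}\dd\nu_n\leq\dE\|\kappa_nM_1\|^{1/4}+|z|^{1/4}\leq C$. Large singular values are thus controlled.

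Apply Proposition \ref{pr:sn} with $w=z/\kappa_n$. Apply also Proposition \ref{pr:weg} and \eqref{eq:conc} at the dyadic points of $[n^{-b},1]$. Outside an event of probability $O(n^{-1/\al+\veps})$, we find that $\nu_n([0,n^{-b}])=0$ and $\nu_n([0,t])\leq C(t^\gamma+n^{-1/4})$ for all $t\leq1$. Then, for $\de\in(0,1)$,
\[
\int_0^{\de^2}|\log s|\,\nu_n(\dd s)\leq2\int_0^\de\nu_n([0,t])\frac{\dd t}t\leq C\de^\gamma+Cn^{-1/4}\log n.
\]
For small $\veps$, the exceptional probability tends to zero, and it is summable if $\al<1$. The theorem follows from Lemma \ref{le:sv} and \eqref{eq:pot}.
\end{proof}

\subsection{A small ball estimate}

\begin{lemma}\label{le:ball}
Let $u_1,\dots,u_m$, $m\geq2$, be vectors of norm at least $1$ in a finite-dimensional Euclidean space. For every vector $y$ and every $t\geq1$,
\[
\dP\Big(\Big\|\sum_{j=1}^mX_{1,j}u_j-y\Big\|\leq t\Big)\leq\frac{Ct}{a_m},
\]
where $C$ depends only on the law of $\bx$.
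\end{lemma}

\begin{proof}
By conditioning on one term, we may assume that $m$ is even. Let $\psi$ be the characteristic function of $\bx$, and let $T$ be a sum of $m/2$ independent copies of $X_{1,1}-X_{1,2}$. The characteristic function of $T$ is $|\psi|^m$. For $|u|\leq u_0$ with $u_0$ small, the event $\{|u|X_{1,2}\leq1,\ 2<|u|X_{1,1}\leq3\}$ shows that
\[
1-|\psi(u)|^2=\dE\big[1-\cos\big(u(X_{1,1}-X_{1,2})\big)\big]\geq c\,\dP(\bx>1/|u|).
\]
Potter's bounds give $m\dP(\bx>a_m/v)\geq cv^{\al/2}$ for $1\leq v\leq u_0a_m$. Hence, by Esseen's inequality \cite[Chap.~III]{P},
\[
\sup_x\dP(x\leq T\leq x+1)\leq C\int_{-u_0}^{u_0}|\psi(u)|^m\dd u\leq C/a_m.
\]
Let $G$ be an independent standard Gaussian vector. Up to a factor $\e^{1/2}$, the probability in the lemma is bounded by
\[
\dE\exp\Big(-\frac{\|\sum_jX_{1,j}u_j-y\|^2}{2t^2}\Big)\leq\dE\prod_j\big|\psi(\langle G,u_j\rangle/t)\big|\leq\max_j\dE\big|\psi(\langle G,u_j\rangle/t)\big|^m,
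\]
where we used H\"older's inequality. The $j$-th term equals $\dE\exp(-\|u_j\|^2T^2/2t^2)$, which is at most $\dE\exp(-T^2/2t^2)\leq Ct/a_m$.
\end{proof}

\subsection{The smallest singular value}

\begin{proof}[Proof of Proposition \ref{pr:sn}]
Let $Y=X-w\,\mathrm{diag}(\rho_1,\dots,\rho_n)$, so that
\begin{equation}\label{eq:Yv}
(Yv)_i=\sum_jX_{i,j}(v_j-wv_i).
\end{equation}
The rows of $Y$ are independent. Write $Y^{(i)}$ for $Y$ with row $i$ removed. Choose $K\geq1$ so that, with probability at least $1-n^{-1/\al}$, one has $\|Y\|\leq n^K$ and $0<\rho_i\leq n^K$ for all $i$. On this event $s_n(M-w)\geq n^{-K}s_n(Y)$. Fix a small $\de>0$, and set $k=\lfloor n^{1-\de}\rfloor$ and $\tau=n^{-K-2}$.

We first consider structured vectors. Let $|I|=k$, and let $v$ be a unit vector equal to a constant $a$ outside $I$. The vector $(v_j-wa)_j$ has a coordinate of modulus at least $1/(2R^2\sqrt n)$. Indeed, if $|a|\geq1/(2R\sqrt n)$, any $j\notin I$ will do, and otherwise we take the largest coordinate of $v$. Since $\bx$ is not constant, $\sup_x\dP(|\bx-x|\leq c)\leq1-c$ for some $c>0$. By \eqref{eq:Yv}, each of the independent variables $|(Yv)_i|$, $i\notin I$, exceeds $c/\sqrt n$ with probability at least $c$. So at least two of them do, except with probability $\e^{-cn}$.

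Similarly, let $y$ be a unit vector supported on $I$. The variables $(y^\top Y)_j=\sum_{i\in I}y_iX_{i,j}$, $j\notin I$, are independent, and the same conclusion holds for them.

Both families of vectors, with $I$ varying, have $n^{-K-1}$-nets of size $\e^{O(k\log n)}=\e^{o(n)}$. Hence there is an event $E$, with $\dP(E^c)\leq2n^{-1/\al}$, on which the bounds on $\|Y\|$ and $\rho_i$ hold and
\[
\min_i\|Y^{(i)}v\|\geq1/n,\qquad\|y^\top Y\|\geq1/n
\]
for all such $v$ and $y$. A vector with coordinates smaller than $\tau$ has norm at most $n^{-K-3/2}$. Therefore, on $E$:
\begin{enumerate}[(i)]
\item if $v$ is a unit vector with $Y^{(i)}v=0$, and $a\in\dC$, then $|v_j-a|\geq\tau$ for more than $k$ indices $j$;
\item if $y$ is a unit vector with $\|y^\top Y\|\leq\tau^2$, then $|y_i|\geq\tau$ for more than $k$ indices $i$.
\end{enumerate}

Choose a unit vector $v^{(i)}\in\ker Y^{(i)}$ as a function of $Y^{(i)}$. Let $E_i$ be the event that $|(Yv^{(i)})_i|\leq\tau$ and that $|v^{(i)}_j-wv^{(i)}_i|\geq\tau$ for more than $k$ indices $j$. Conditioning on $Y^{(i)}$, \eqref{eq:Yv} and Lemma \ref{le:ball} give $\dP(E_i)\leq C/a_k$.

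Suppose that $E$ holds and $s_n(Y)\leq\tau^2$, and take $y$ as in (ii). Since $y^\top Yv^{(i)}=y_i(Yv^{(i)})_i$, properties (i) and (ii) show that more than $k$ of the events $E_i$ occur. By Markov's inequality,
\[
\dP\big(s_n(M-w)\leq n^{-K}\tau^2\big)\leq2n^{-1/\al}+\frac{Cn}{ka_k}=n^{\de-(1-\de)/\al+o(1)}.
\]
It remains to take $\de$ small.
\end{proof}

\subsection{Intermediate singular values}

\begin{proof}[Proof of Proposition \ref{pr:weg}]
We may assume that $n$ is large. Let $N=\kappa_nM-z$, let $n^{3/4}\leq k\leq n/2$, and set $\de=k/n$. For $i\leq n-k$, let $d_i$ be the distance from row $i$ of $N$ to the span of the other rows of index at most $n-k$. Let $Q$ be the projection on the orthogonal complement of these other rows and of the basis vector $e_i$. Then $Q$ is independent of $X_i$, has rank at least $k$, and satisfies $d_i\geq\kappa_n\|QX_i\|/\rho_i$ when $\rho_i>0$.

Since $\sum_j\|Qe_j\|^2\geq k$, at least $m=\lceil k/2\rceil$ indices satisfy $\|Qe_j\|^2\geq\de/2$. Also $\de a_m\geq1$, because $\al<2$. Lemmas \ref{le:ball} and \ref{le:rows} give
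\[
\dP\big(\|QX_i\|\leq\de^{3/2}a_m/\sqrt2\big)\leq C\de,\qquad\dP\big(\rho_i>\de^{-4/\al}\kappa_na_n\big)\leq C\de.
\]
By \eqref{eq:potter}, it follows that $\dP(d_i\leq c\de^q)\leq C\de$ with $q=3/2+6/\al$.

Let $N'$ consist of the rows $i\leq n-k$ with $d_i>c\de^q$. On average, at most $C\de n$ rows of $N$ have been deleted. The sum of the inverse squared singular values of $N'$ equals the sum of the inverse squared distances of each row to the span of the others \cite[Lem.~A.4]{TV}. It is therefore at most $nc^{-2}\de^{-2q}$, and $N'$ has at most $\de n$ singular values in $[0,c\de^{q+1/2}]$. By interlacing,
\[
\dE\nu_N([0,c\de^{q+1/2}])\leq C\de.
\]
Since $q+1/2=1/\gamma$, the proposition follows by varying $k$.
\end{proof}

\section{Convergence of the characteristic polynomial}\label{se:cp}

From now on $\al\in(0,1)$. Define
\[
q_n(u):=\det(1-uM),\qquad C_{\ell,p}:=\sum_{w\in\Pi_\ell}w^p.
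\]

\begin{proposition}\label{pr:cp}
In the space of holomorphic functions on $\{|u|<1/r_\al\}$, with locally uniform convergence, $q_n$ converges in distribution to
\begin{equation}\label{eq:q}
q(u):=(1-u)\exp\Big(-\sum_{\ell\geq1}\big(C_{\ell,1}-\tfrac1\ell\big)u^\ell\Big)\prod_{\ell\geq1}\prod_{w\in\Pi_\ell}(1-wu^\ell)\,\e^{wu^\ell}.
\end{equation}
The series and the product converge absolutely and locally uniformly, almost surely.
\end{proposition}

The zeros of $q$ are those of its factors, and the zeros of $q_n$ are the inverses of the non-zero eigenvalues of $M$. Thus \eqref{eq:out} follows from Proposition \ref{pr:cp}, by Skorokhod's representation and Hurwitz's theorem. To prove the proposition, we identify the limit of the Taylor coefficients and then prove tightness.

\subsection{Short cycles}

\begin{lemma}[Traces]\label{le:tr}
The variables $\tr M^k$, $k\geq1$, converge jointly in distribution to $\tau_k:=\sum_{\ell|k}\ell\,C_{\ell,k/\ell}$.
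\end{lemma}

\begin{proof}
Let $C^n_{\ell,p}$ be the sum, over directed cycles of length $\ell$ in $\{1,\dots,n\}$, of the $p$-th power of the product of the entries of $M$ along the cycle. Loops count as cycles of length one. By Lemma \ref{le:rows}, a directed graph with $v$ vertices and $e$ distinct edges, with fixed multiplicities, contributes $O(n^{v-e})$ to the expectations below.

A closed walk has $e>v$ unless it winds around a single cycle. Hence $\tr M^k-\sum_{\ell|k}\ell\,C^n_{\ell,k/\ell}\to0$ in $L^1$. Likewise, a union of cycles has $e>v$ unless any two of them are equal or vertex-disjoint. It follows that
\[
\dE\prod_{a=1}^dC^n_{\ell_a,p_a}\longrightarrow\sum_{\mathcal P}\prod_{B\in\mathcal P}\frac1{\ell_B}\,\phi\Big(\sum_{a\in B}p_a\Big)^{\ell_B}.
\]
Here $\mathcal P$ ranges over the partitions of $\{1,\dots,d\}$ such that $\ell_a$ takes a constant value $\ell_B$ on each block $B$. Since $\int w^p\Lambda_\ell(\dd w)=\phi(p)^\ell$, the limit equals $\dE\prod_aC_{\ell_a,p_a}$. By Campbell's formula the variables $C_{\ell,p}$ have all exponential moments, so the method of moments applies.
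\end{proof}

\subsection{Tightness}
Write $\sigma_k(N)$ for the sum of the principal minors of order $k$ of $N$, so that $q_n(u)=\sum_k(-u)^k\sigma_k(M)$.

\begin{lemma}[Principal minors]\label{le:minors}
Let $N$ be an $n\times n$ complex matrix, $n\geq2$, with i.i.d.\ exchangeable rows such that $\sum_j|N_{1,j}|\leq K$. For $k\geq1$,
\[
\dE|\sigma_k(N)|\leq\Big(\dE\sum_j|N_{1,j}|\Big)^k,\qquad
\dE|\sigma_k(N)|^2\leq5K^2\Big(\dE\sum_j|N_{1,j}|^2+\frac{K^2}{n-1}\Big)^{k-1}.
\]
\end{lemma}

\begin{proof}
The first bound follows by expanding the minors. For the second, write $\dE N_{1,1}=m$ and $\dE N_{1,i}\overline{N_{1,j}}=a\de_{i,j}+b$, where $a\geq0$ and $b$ is real. If the pairs of rows $(U_i,V_i)$ of two $k\times k$ matrices are i.i.d., then
\[
\dE[\det U\,\overline{\det V}]=k!\det\big(\dE U_{1,p}\overline{V_{1,p'}}\big)_{p,p'}.
\]
We compute $\dE[\det N_{I,I}\,\overline{\det N_{J,J}}]$ for $|I|=|J|=k$.

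If $I=J$, it equals $k!\,a^{k-1}(a+kb)$. If $|I\setminus J|\geq2$, it vanishes, because integrating the rows in $I\setminus J$ makes them equal. Finally, suppose that $I=L\cup\{i\}$ and $J=L\cup\{j\}$ with $i\neq j$. Integrating row $i$ turns $\det N_{I,I}$ into $m\det(N_{p,p'}-N_{p,i})_{p,p'\in L}$, and similarly for $J$. Since $\dE(N_{1,p}-N_{1,i})\overline{(N_{1,p'}-N_{1,j})}=a\de_{p,p'}$ for $p,p'\in L$, the expectation equals $|m|^2(k-1)!\,a^{k-1}$.

Summing over $I$ and $J$,
\[
\dE|\sigma_k(N)|^2\leq(na)^{k-1}\big(na+n^2|b|+n^2|m|^2\big).
\]
To conclude, note that $n|m|\leq K$, $n(n-1)|b|\leq K^2$, and $na\leq\dE\sum_j|N_{1,j}|^2+n|b|\leq2K^2$.
\end{proof}

\begin{lemma}[Interpolation]\label{le:interp}
For every $r>r_\al$ there is $C$ such that $\dE|\sigma_k(M)|\leq Cr^k$ for all large $n$ and all $k\leq n$.
\end{lemma}

\begin{proof}
Let $s=s_\al\in(1,2]$, so that $\phi(s)=r_\al^s$. Choose $\de\in(0,1)$ with $\phi(s)+\de^{s-1}<r^s$. For $\theta\in\dC$, define
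\[
N(\theta)_{i,j}:=M_{i,j}(M_{i,j}\vee\de)^\theta.
\]
This matrix has i.i.d.\ exchangeable rows. For fixed $n$, the map $\theta\mapsto\sigma_k(N(\theta))$ is bounded and analytic in the strip $s/2-1\leq\Re\theta\leq s-1$.

On the line $\Re\theta=s-1$ we have $\sum_j|N(\theta)_{1,j}|\leq\sum_jM_{1,j}^s+\de^{s-1}$. On the line $\Re\theta=s/2-1$ we have $\sum_j|N(\theta)_{1,j}|^2\leq\sum_jM_{1,j}^s$ and $\sum_j|N(\theta)_{1,j}|\leq\de^{s/2-1}$. For large $n$, Lemmas \ref{le:rows} and \ref{le:minors} give
\[
\|\sigma_k(N(\theta))\|_{L^1}\leq r^{sk}\quad(\Re\theta=s-1),\qquad
\|\sigma_k(N(\theta))\|_{L^2}\leq Cr^{sk/2}\quad(\Re\theta=s/2-1).
\]
Set $t=2(s-1)/s$. Then $(1-t)(s-1)+t(s/2-1)=0$ and $(1-t)+t/2=1/s$. Complex interpolation between $L^1$ and $L^2$ \cite[Th.~5.1.1]{BL} yields
\[
\|\sigma_k(N(0))\|_{L^s}\leq(r^{sk})^{1-t}(Cr^{sk/2})^t=C^tr^k,
\]
and $N(0)=M$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:cp}]
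Let $s=s_\al$ and $R<1/r_\al$. We have
\[
\dE\sum_\ell\sum_{w\in\Pi_\ell}(wR^\ell)^s=\sum_\ell\frac{(Rr_\al)^{s\ell}}\ell<\infty.
\]
As $s\leq2$, almost surely $\sum_{\ell,w}(wR^\ell)^2<\infty$, and the product in \eqref{eq:q} converges on $|u|\leq R$. Next, split $C_{\ell,1}$ at $w=r_\al^\ell$, and use the mean above this level and the variance below it:
\[
\dE\big|C_{\ell,1}-\tfrac1\ell\big|\leq2\int_{w>r_\al^\ell}w\,\dd\Lambda_\ell+\Big(\int_{w\leq r_\al^\ell}w^2\,\dd\Lambda_\ell\Big)^{1/2}\leq3r_\al^\ell.
\]
So the series converges as well.

For $|u|<1$, expanding the logarithms gives $q(u)=\exp(-\sum_k\tau_ku^k/k)$ and $q_n(u)=\exp(-\sum_k\tr(M^k)u^k/k)$. By Lemma \ref{le:tr}, the Taylor coefficients of $q_n$ converge jointly in distribution to those of $q$. By Lemma \ref{le:interp}, $\dE\sup_{|u|\leq R}|q_n(u)|$ is bounded for every $R<1/r_\al$. Montel's theorem gives tightness, and the proposition follows.
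\end{proof}

\section{The limiting eigenvalue distribution}\label{se:tree}

By \eqref{eq:out}, for every $r>r_\al$ the number of eigenvalues of modulus at least $r$ is tight. With Theorem \ref{th:bulk}, this shows that $\mu_\al$ is carried by $\{|z|\leq r_\al\}$. As $\mu_\al$ is isotropic, it remains to study
\[
m(r):=\mu_\al(\{|z|\leq r\}).
\]

\subsection{The tree and its recursions}
We recall the limiting tree of \cite[Sec.~2.2 and 3]{BCCP}. It is bipartite, with row vertices and column vertices. Each vertex belongs to exactly one \emph{diagonal} edge, whose weight is $-r$. Three random trees are defined recursively, all Poisson processes and all copies being independent.
\begin{itemize}
\item The root of $\mathsf F$ is a row vertex. It is joined, by edges of weights $\zeta_j$, to the column roots of copies of $\mathsf T$.
\item The root of $\mathsf B$ is a column vertex carrying a process $(\xi_k)$. Its $k$-th child carries another such process $(\xi_{k,j})_j$, with sum $S_k$, and the edge to this child has weight $\xi_k/(\xi_k+S_k)$. The child is joined to the column roots of copies of $\mathsf T$ by edges of weights $\xi_{k,j}/(\xi_k+S_k)$, and to the root of a copy of $\mathsf B$ by a diagonal edge.
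\item The tree $\mathsf T$ is obtained by joining the root $o$ of $\mathsf F$ to the root $\bar o$ of $\mathsf B$ by a diagonal edge. We call $o$ its row root and $\bar o$ its column root.
\end{itemize}
Let $H(r)$ be the weighted adjacency operator of $\mathsf T$, and let
\[
H_n(r):=\begin{pmatrix}0&M-r\\M^\top-r&0\end{pmatrix}.
\]
By \cite[Th.~3.1]{BCCP}, $H(r)$ is almost surely essentially self-adjoint on finitely supported vectors. Moreover, for Pareto weights, there are a coupling and a relabeling of the indices, sending $1$ to $o$, under which $H_n(r)\to H(r)$ strongly on these vectors. Hence the resolvents converge strongly. The index $n+1$ is eventually sent to $\bar o$, since no other entry in the first row of $H_n(r)$ can be negative.

Fix $\eta\in(0,1]$, and write $w_{uv}$ for the \emph{squared} weight of the edge $uv$. Delete this edge. The diagonal entry at $u$ of the resolvent at $i\eta$ is then of the form $iy_{u\to v}$, with $y_{u\to v}>0$. The tree recursion \cite[Lem.~3.4]{BCCP} reads
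\begin{equation}\label{eq:rec}
y_{u\to v}=\Big(\eta+\sum_{v'\sim u,\,v'\neq v}w_{uv'}\,y_{v'\to u}\Big)^{-1}.
\end{equation}
The variables $A:=1/y_{o\to\bar o}$ and $B:=1/y_{\bar o\to o}$ are independent. The block of $(H(r)-i\eta)^{-1}$ at $(o,\bar o)$ is
\[
\begin{pmatrix}-iA&-r\\-r&-iB\end{pmatrix}^{-1}=\frac1{AB+r^2}\begin{pmatrix}iB&-r\\-r&iA\end{pmatrix}.
\]
With $h:=A/(AB+r^2)$, equation \eqref{eq:rec} gives
\begin{gather}
A=\eta+\sum_j\zeta_j^2\,\frac{A_j}{A_jB_j+r^2},\label{eq:A}\\
B=\eta+\sum_kY_k,\qquad Y_k:=\frac{\xi_k^2}{(\xi_k+S_k)^2(\eta+r^2/B_k)+V_k},\qquad V_k:=\sum_j\xi_{k,j}^2h_{k,j}.\label{eq:B}
\end{gather}
In each line, the variables $A_j,B_j,B_k,h_{k,j}$ are independent copies of $A,B,B,h$, independent of the Poisson processes.

As in \cite{CZ}, we introduce
\[
m_\eta(r):=\dE\frac{r^2}{AB+r^2},\qquad L_\eta(r):=\frac12\int\log(s^2+\eta^2)\,\nu_{\al,r}(\dd s).
\]
The function $m_\eta$ is continuous, because $\|H(r)-H(r')\|=|r-r'|$. The derivative in $r$ of $\frac1{2n}\dE\log|\det(H_n(r)-i\eta)|$ is $-\dE[(H_n(r)-i\eta)^{-1}]_{1,n+1}$. It is bounded by $1/\eta$ and converges to $m_\eta(r)/r$. Therefore
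\begin{equation}\label{eq:L}
L_\eta(r')-L_\eta(r)=\int_r^{r'}m_\eta(t)\frac{\dd t}t.
\end{equation}

\subsection{Proof of Theorem \ref{th:disc}}
We need two estimates, both uniform in $\eta$.

\begin{proposition}[Mass near the edge]\label{pr:edge}
If $0<r<r_\al$, then $\sup_{\eta\leq1}m_\eta(r)<1$.
\end{proposition}

\begin{proposition}[Increments]\label{pr:inc}
The function $m_\eta$ is non-decreasing. For all $r_0,c_0\in(0,1)$ there is $C$ such that, whenever $\eta\leq1$, $r_0\leq r<r'\leq1$ and $m_\eta(r')\leq1-c_0$,
\[
C^{-1}\log(r'/r)\leq m_\eta(r')-m_\eta(r)\leq C\log(r'/r).
\]
\end{proposition}

By \eqref{eq:pot} and isotropy, for almost all $r$,
\[
\lim_{\eta\to0}L_\eta(r)=\int\log s\;\nu_{\al,r}(\dd s)=\int\log(r\vee|\la|)\,\mu_\al(\dd\la).
\]
The increments of the right-hand side are the integrals of $m(t)/t$. By \eqref{eq:L} and monotonicity, $m_\eta(r)\to m(r)$ at every continuity point of $m$. Propositions \ref{pr:edge} and \ref{pr:inc} then show that $m$ is increasing and bi-Lipschitz on every compact subinterval of $(0,r_\al)$.

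It remains to exclude mass at the origin and on the circle of radius $r_\al$. Proposition \ref{pr:weg} implies that $\int\log s\,\nu_{\al,r}(\dd s)\geq-C$ uniformly in $r$. Hence $\mu_\al(\{0\})\log r\geq-C$ for almost all $r<1$, and $\mu_\al(\{0\})=0$.

Suppose that the circle has mass $3c_0>0$, and take $r_\al/2<r_1<r_\al<r_2<1$. For small $\eta$ we have $m_\eta(r_1)\leq1-2c_0$ and $m_\eta(r_2)>1-c_0$. By continuity, $m_\eta(r')=1-c_0$ for some $r'\in(r_1,r_2)$. Proposition \ref{pr:inc} gives $c_0\leq C\log(r_2/r_1)$, which is false when $r_2/r_1$ is close to $1$.

Thus $m$ is absolutely continuous, and $\mu_\al$ has density $\frac1{2\pi r}\frac{\dd m}{\dd r}$ at radius $r$. This proves Theorem \ref{th:disc}, given the two propositions. \qed

\subsection{Mass near the edge}
Iterating \eqref{eq:A} produces variables $A_v,B_v$ indexed by finite words $v$ on $\dN$, and independent PD($\al$) weights on the children of each word. Let $\zeta(v)$ be the product of these weights along the path to $v$, and set $Z_k(s):=\sum_{|v|=k}\zeta(v)^s$. The next lemma is a classical free energy bound; compare \cite{DS}.

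\begin{lemma}\label{le:free}
One has $\liminf_k\frac1k\dE\log Z_k(2)\geq2\log r_\al$.
\end{lemma}

\begin{proof}
Let $f=\log\phi$ and $1<s<s_*$. Then $Z_1(s)\leq1$ and $sf'(s)<f(s)$. Under these conditions, Biggins' theorem \cite{B,L} states that $Z_k(s)/\phi(s)^k$ converges almost surely to a limit of mean one. The limit can vanish only if it vanishes in each of the infinitely many independent subtrees of the root. So it is almost surely positive.

The sequence $\frac1k\log Z_k(s)$ is non-positive. It is bounded below by an average of i.i.d.\ integrable variables, obtained by following the first child at each step. Hence it is uniformly integrable, and $\frac1k\dE\log Z_k(s)\to f(s)$. This proves the lemma if $s_*>2$.

If $s_*\leq2$, take $1<s_1<s_2<s_*$. By convexity of $\log Z_k$, the lower limit in the lemma is at least
\[
f(s_2)+(2-s_2)\frac{f(s_2)-f(s_1)}{s_2-s_1}.
\]
As $s_1,s_2\to s_*$, this tends to $f(s_*)+(2-s_*)f'(s_*)=2f(s_*)/s_*=2\log r_\al$.
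\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:edge}]
Fix $k$ with $\dE\log Z_k(2)>2k\log r$. Let $\chi_v$ be i.i.d.\ Bernoulli variables of mean $1-\de$, independent of the weights, and let $\chi(v)$ be their product along the path to $v$. Set
\[
T(v):=\frac{\zeta(v)^2\chi(v)}{((1+\de)r^2)^{|v|}},\qquad W:=\sum_{|v|=k}T(v).
\]
The variable $\log W$ is bounded above. It is also integrable, as one sees by following at each step the first child with $\chi_v=1$. By monotone convergence, we may fix $\de>0$ such that $\dE\log W>0$. Neither $k$ nor $\de$ depends on $\eta$.

Choose $b>0$ with $\dP(B\leq b)\geq1-\de$ and $\dP(B\geq b)\geq\de$. Using extra randomness, realize $\chi_v\leq\ind_{\{B_v\leq b\}}$. Put $U_v:=1\wedge(bA_v/\de r^2)$, and write $U$ for its value at the root. If $B_j\leq b$, then $A_j/(A_jB_j+r^2)\geq\de U_j/((1+\de)b)$. So \eqref{eq:A} yields
\[
U\geq1\wedge\sum_jT(j)U_j,
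\]
and similarly at every word. Since $\sum_jT(j)\leq r^{-2}$ and $r<1$, induction on $k$ gives
\[
U\geq\sum_{|v|=k}T(v)\,(U_v\wedge r^{2k}).
\]
The variables $U_v$, $|v|=k$, have the law of $U$ and are independent of $(T(v))_{|v|=k}$. Also $\log U$ is bounded, since $A\geq\eta$. Concavity of the logarithm gives $\dE\log U\geq\dE\log W+\dE\log(U\wedge r^{2k})$. Hence
\[
0<\dE\log W\leq\dE\log^+(U/r^{2k})\leq2k\log(1/r)\,\dP(U>r^{2k}).
\]
Thus $\dP(bA\geq\de r^{2k+2})\geq c$, with $c$ independent of $\eta$. By independence, $\dP(AB\geq\de r^{2k+2})\geq c\de$. This bounds $1-m_\eta(r)=\dE[AB/(AB+r^2)]$ from below.
\end{proof}

\subsection{Moment bounds}
Assign each child $k$ of $\bar o$ to class $1$ or $2$ by an independent fair coin. Let $B^{(i)}$ be $\eta/2$ plus the sum of the $Y_k$ in class $i$. Then $B=B^{(1)}+B^{(2)}$, and the two terms are i.i.d.\ by Poisson thinning.

\begin{lemma}\label{le:mom}
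For all $\eta,r>0$ one has $\dE[AB]<\infty$. If $\eta\leq1$, $r\geq r_0$ and $m_\eta(r)\leq1-c_0$, then
\[
\dE[AB]\leq C\qquad\text{and}\qquad\dE[B^{(1)}/B^{(2)}]\leq C,
\]
where $C$ depends only on $\al$, $r_0$ and $c_0$.
\end{lemma}

\begin{proof}
We have $A\leq\eta+1/\eta$ and $Y_k\leq\eta^{-1}(1\wedge\xi_k^2/S_k^2)$. Campbell's formula gives $\dE B\leq\eta+C\eta^{-1}\dE S^{-\al}$, which proves the first claim.

Let $\be=\al/2$ and $\Sigma=\sum_k\xi_k^2$. This positive $\be$-stable variable has all negative moments. For i.i.d.\ non-negative marks $Z_k$, independent of $(\xi_k)$, the mapping theorem gives
\begin{equation}\label{eq:stable}
\sum_k\xi_k^2Z_k\overset d=(\dE Z_1^\be)^{1/\be}\,\Sigma.
\end{equation}
We take
\[
Z_k:=\big(S_k^2(\eta+r^2/B_k)+V_k\big)^{-1},\qquad b:=\eta+(\dE Z_1^\be)^{1/\be}.
\]
Since $Z_k\leq1/(\eta S_k^2)$, we have $\eta b\leq C$. We show that $b$ is the order of magnitude of $B$.

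First, $Y_k\leq\xi_k^2Z_k$. So \eqref{eq:stable} gives $\dP(B>Kb)\leq\dP(\Sigma>K)$ for $K\geq1$.

Second, $Y_k\geq\xi_k^2Z_k/4$ when $\xi_k\leq S_k$. The number of $k$ in class $i$ with $2\sqrt{t/Z_k}<\xi_k\leq S_k$ is Poisson, with mean at least $\frac12\big(\dE(Z_1/4t)^\be-\dE S^{-\al}\big)$. Hence
\[
\dP(B^{(i)}\leq t)\leq C\exp\Big(-\frac12\Big(\frac{b-\eta}{4t}\Big)^\be\Big).
\]
Together with $B^{(i)}\geq\eta/2$, this gives $\dE[1/B^{(i)}]\leq C/b$. Since $h\leq1/B$, \eqref{eq:A} then yields $\dE A\leq\eta+C/b\leq C/b$.

Third, the variable $hB=AB/(AB+r^2)$ lies in $[0,1]$ and has mean at least $c_0$. Thus $\dP(hB\geq c_0/2)\geq c_0/2$. With the first step, for $K$ large, we obtain $\dE h^\be\geq cb^{-\be}$. Applying \eqref{eq:stable} to $V_1$ gives $\dE V_1^{-\be}\leq Cb^\be$. Now $Y_k\leq(\xi_k^2/V_k)\wedge(B_k/r^2)$, and $V_k$ is independent of $B_k$. By Campbell's formula and Jensen's inequality,
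\[
\dE B\leq\eta+\frac1{1-\be}\,\dE[V_1^{-\be}]\,\dE[(B/r^2)^{1-\be}]\leq b+Cb^\be(\dE B)^{1-\be}.
\]
As $\dE B$ is finite, it follows that $\dE B\leq Cb$. Both bounds now follow by independence.
\end{proof}

\subsection{An entropy inequality}
For $a,b\in(0,1)$, write $\mathrm k(a|b):=a\log\frac ab+(1-a)\log\frac{1-a}{1-b}\geq0$. The non-negativity of the left-hand side in the next lemma is the concavity property from \cite{V}. We need it with a remainder.

\begin{lemma}\label{le:ent}
Let $\pi,p$ be positive probability vectors on a countable set $\{d\}\sqcup I_1\sqcup I_2$, with finite relative entropy and with $I_1,I_2$ non-empty. Then
\[
\sum_e\pi_e\log\frac{\pi_e}{p_e}-\frac12\sum_e\mathrm k(\pi_e|p_e)\geq\frac{(\pi_d-p_d)^2}{4R},\qquad
R:=\max_{x\in\{\pi,p\}}\Big(\frac{x(I_1)}{x(I_2)}+\frac{x(I_2)}{x(I_1)}\Big).
\]
\end{lemma}

\begin{proof}
Let $v=\pi-p$ and $x=p+tv$ for $t\in[0,1]$. By Taylor's formula, the left-hand side equals $\frac12\int_0^1(1-t)Q\,\dd t$, where
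\[
Q:=\sum_e\frac{v_e^2}{x_e}-\sum_e\frac{v_e^2}{1-x_e}=\sum_ex_eQ_e,\qquad
Q_e:=\min_a\sum_{f\neq e}x_f\Big(\frac{v_f}{x_f}-a\Big)^2.
\]
Indeed, $\sum_fv_f=0$ implies that $Q_e=\sum_fv_f^2/x_f-v_e^2/(x_e(1-x_e))$.

Write $x_i=x(I_i)$ and $\theta_i=v_d/x_d-v(I_i)/x_i$. For $e\in I_1$, keep only the terms $f\in\{d\}\cup I_2$ and apply Jensen's inequality on $I_2$. This gives $Q_e\geq x_dx_2\theta_2^2$. The same argument applies to $e\in I_2$, so
\[
Q\geq x_dx_1x_2(\theta_1^2+\theta_2^2).
\]
On the other hand, $v_d=x_d(x_1\theta_1+x_2\theta_2)$. By the Cauchy--Schwarz inequality, $v_d^2\leq(x_1/x_2+x_2/x_1)Q$. The ratio $x_1/x_2$ is monotone in $t$, so $v_d^2\leq RQ$. Integrating in $t$ ends the proof.
\end{proof}

\subsection{Proof of Proposition \ref{pr:inc}}
For a vertex $u$ and an edge $uv$ of $\mathsf T$, define
\[
g_u:=\Big(\eta+\sum_{v\sim u}w_{uv}y_{v\to u}\Big)^{-1},\qquad p_u:=\eta g_u,\qquad p_{uv}:=w_{uv}y_{v\to u}g_u.
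\]
These are the monomer and dimer probabilities. By \eqref{eq:rec},
\begin{equation}\label{eq:bethe}
p_u+\sum_{v\sim u}p_{uv}=1,\qquad
p_{uv}=p_{vu}=\frac{w_{uv}y_{u\to v}y_{v\to u}}{1+w_{uv}y_{u\to v}y_{v\to u}},\qquad
p_{uv}(1-p_{uv})=w_{uv}g_ug_v.
\end{equation}
On the diagonal edge $d=o\bar o$, one has $p_d=r^2/(AB+r^2)$.

Fix $r<r'$. We use primes for the quantities at radius $r'$, on the same tree, and set
\[
m:=m_\eta(r),\qquad m':=m_\eta(r'),\qquad\Delta:=2\log(r'/r),\qquad\ell_u:=\log(g'_u/g_u).
\]
The squared weights at a row vertex $u$ sum to at most $1+r^2$. So $y_{u\to v}$ lies between two positive constants depending on $\eta$ and $r$. By \eqref{eq:rec}, all the ratios $y'/y$, $g'/g$ and $p'/p$ therefore lie between two positive constants depending on $\eta,r,r'$. By \eqref{eq:bethe}, also $|\log\frac{1-p'_{uv}}{1-p_{uv}}|\leq C_{\eta,r,r'}\,p_{uv}$. These bounds make all the sums below absolutely integrable.

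For $\veps\in[0,1)$, let $p^\veps$ be $(1-\veps)p$ plus a mass $\veps$ on each diagonal edge. It still satisfies the first identity in \eqref{eq:bethe}. For $\pi=p'$ or $\pi=p^\veps$, set
\[
J_u(\pi|p):=\pi_u\log\frac{\pi_u}{p_u}+\sum_{v\sim u}\Big(\pi_{uv}\log\frac{\pi_{uv}}{p_{uv}}-\frac12\mathrm k(\pi_{uv}|p_{uv})\Big),\qquad
J(\pi|p):=\dE[J_o(\pi|p)+J_{\bar o}(\pi|p)].
\]
Define $J(\pi|p')$ in the same way. Split the monomer at $u$ into two states of equal mass, and discard their non-negative terms $\mathrm k$. Lemma \ref{le:ent} then shows that all the $J_u$ are non-negative.

We also have
\begin{equation}\label{eq:Jeps}
J(p^\veps|p)\leq2\veps^2\,\dE[1/p_d].
\end{equation}
Indeed, at $u\in\{o,\bar o\}$ the relative entropy is $(1-\veps)\sum p\log(p^\veps/p)+\veps\log(p^\veps_d/p_d)$. The first term is non-positive, and the second is at most $\veps^2/p_d$.

\emph{A linear identity.} By the last relation in \eqref{eq:bethe},
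\[
J_u(\pi|p)-J_u(\pi|p')=\pi_u\ell_u+\frac12\sum_{v\sim u}\pi_{uv}\big(\Delta\ind_{\{uv\text{ diagonal}\}}+\ell_u+\ell_v\big)-\frac12\sum_{v\sim u}\log\frac{1-p'_{uv}}{1-p_{uv}}.
\]
We claim that
\begin{equation}\label{eq:mtp}
\dE\sum_{u\in\{o,\bar o\}}\sum_{v\sim u}\pi_{uv}(\ell_v-\ell_u)=0.
\end{equation}
The diagonal edge contributes zero. For another edge $uv$, with $u$ a row vertex, $\pi_{uv}(\ell_v-\ell_u)$ is a fixed function $\Phi$ of the weight of the edge and of the four variables $y,y'$ on it. By the Mecke formula \cite[Th.~4.1]{LP}, the expected sum of $\Phi$ over the non-diagonal edges at $o$, and the one at $\bar o$, are both equal to
\[
\int_0^\infty\dE_t[\Phi]\,\al t^{-\al-1}\dd t.
\]
Under $\dE_t$, the edge joins the column root of a copy of $\mathsf T$ to an independent row vertex, built as a child of the root of $\mathsf B$ with $\xi_k=t$. The two sums enter \eqref{eq:mtp} with opposite signs, which proves the claim.

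Since $\pi_u+\sum_v\pi_{uv}=1$, we conclude that
\begin{equation}\label{eq:lin}
J(\pi|p)-J(\pi|p')=\Delta\,\dE\pi_d-K,
\end{equation}
where $K$ does not depend on $\pi$. Taking $\pi=p'$ and $\pi=p$, and subtracting,
\begin{equation}\label{eq:sym}
\Delta(m'-m)=J(p'|p)+J(p|p')\geq0.
\end{equation}
So $m_\eta$ is non-decreasing. Under the assumptions of the proposition, Lemma \ref{le:mom} therefore applies at both $r$ and $r'$.

\emph{Lower bound.} Equation \eqref{eq:lin} gives $K\leq\Delta m'$ for $\pi=p'$, and $\Delta(m+\veps(1-m))-K\leq J(p^\veps|p)$ for $\pi=p^\veps$. By \eqref{eq:Jeps} and Lemma \ref{le:mom},
\[
\Delta(m'-m)\geq\veps\Delta(1-m)-2\veps^2\big(1+\dE[AB]/r^2\big)\geq c_0\veps\Delta-C\veps^2.
\]
Since $\Delta\leq2\log(1/r_0)$, we may take $\veps=c\Delta$ with $c$ small. This gives $m'-m\geq c'\Delta$.

\emph{Upper bound.} Apply Lemma \ref{le:ent} at $\bar o$, where $I_i$ consists of half of the monomer and of the edges of class $i$. Then $p(I_i)=g_{\bar o}B^{(i)}$, and likewise for $p'$. So $\dE R\leq C$ by Lemma \ref{le:mom}. By the Cauchy--Schwarz inequality and \eqref{eq:sym},
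\[
(m'-m)^2\leq\dE[R]\;\dE\frac{(p'_d-p_d)^2}R\leq4\,\dE[R]\,J(p'|p)\leq C\Delta(m'-m).
\]
Hence $m'-m\leq C\Delta$. \qed

\subsection{End of the proof of Theorem \ref{th:out}}
If $t<r_\al$, Theorems \ref{th:bulk} and \ref{th:disc} show that a positive proportion of the eigenvalues have modulus larger than $t$. Hence $\dP(|\la_2|\leq t)\to0$.

If $r_\al<t<1$, the limit in \eqref{eq:out} has almost surely no point of modulus $t$. So $\dP(|\la_2|\leq t)$ converges to the probability that no $\Pi_\ell$ meets $(t^\ell,1)$, which is $F_\al(t)$.

For every $s\geq1$, Markov's inequality gives
\begin{equation}\label{eq:cher}
\Lambda_\ell\big((t^\ell,1)\big)\leq(\phi(s)t^{-s})^\ell.
\end{equation}
Take $t=1-\veps$ and $s=1/\veps$. Since $\phi(s)=O(s^{-\al})$, the terms $\ell\geq2$ contribute $O(\veps^{2\al})$ to $-\log F_\al(t)$. The first term is $\Lambda((t,1))=\frac{\sin\pi\al}{\pi\al}\big(\frac{1-t}t\big)^\al$. This proves the estimate near $1$.

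Finally, let $t=r_\al$. If $s_*>2$, the bound \eqref{eq:cher} with $s=s_*$ decays geometrically in $\ell$. If $s_*\leq2$, then $(w/r_\al)^{s_*}\Lambda(\dd w)$ is a probability measure. Let $\Xi_\ell$ be a sum of $\ell$ independent copies of $\log(w/r_\al)$ under this law. The Kolmogorov--Rogozin inequality \cite[Chap.~III]{P} bounds the probability that $\Xi_\ell$ lies in any unit interval by $C\ell^{-1/2}$. Hence
\[
\Lambda_\ell\big((r_\al^\ell,1)\big)=\dE\big[\e^{-s_*\Xi_\ell}\ind_{\{\Xi_\ell>0\}}\big]\leq C\ell^{-1/2}.
\]
In both cases the series defining $F_\al(r_\al)$ converges, so $F_\al(r_\al)>0$. \qed

\end{document}
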